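\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\osc}{\operatorname{osc}}

\title[Weak uniqueness with discontinuous diffusion]
{Weak uniqueness for the stochastic heat equation with discontinuous
diffusion: the small mean oscillation regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We establish weak existence and uniqueness in law for the scalar
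stochastic heat equation on the torus, for a class of bounded
nondegenerate diffusion coefficients that may be discontinuous at every
point. We assume that the squared coefficient has small mean oscillation
on short intervals, and that a translation changes it appreciably only
on a set of polynomially small measure. The class contains the H\"older
coefficients of Han~\cite{Han}, all uniformly continuous coefficients,
the critical Sobolev classes $W^{1/p,p}$, and small jumps across fractal
sets. The main estimate bounds the second differences of the transition
semigroup by an arbitrarily small power of the smoothing scale. It
follows from directional convexity and a coupling in which local
perturbations die out.
\end{abstract}
\maketitle

\section{Introduction}
Write $\T=\R/\mathbb Z$ and let $W$ be space-time white noise on
$[0,\infty)\times\T$. This paper concerns the equation
\begin{equation}\label{eq:she}
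 du=\Delta u\,dt+g(u)\,dW,\qquad u(0)=u_0,
\end{equation}
for a Borel function $g:\R\to\R$ with
\begin{equation}\label{eq:ell}
 0<c_0\le |g(z)|\le C_0,\qquad z\in\R.
\end{equation}
A weak solution is an adapted process with continuous $L^2(\T)$ paths
that satisfies the mild form of \eqref{eq:she} on some filtered
probability space.

Han~\cite{Han} proved that the law of a weak solution is unique when
$g$ is H\"older continuous of some positive order. For ordinary
stochastic differential equations, continuity can be replaced by
conditions on averages of the coefficient. We prove a result of this
kind for \eqref{eq:she}. For a bounded function $a$, let $a_I$ be its
mean on an interval $I$ and put
\[
 \osc(a;\ell)=\sup_{|I|\le\ell}\frac1{|I|}\int_I|a(z)-a_I|\,dz.
\]

\begin{theorem}[Weak well-posedness without continuity]\label{thm:main}
For $0<\beta\le1$ and $0<c_0\le C_0$ there is
$\epsilon_0=\epsilon_0(\beta,c_0,C_0)>0$ with the following property.
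Let $g$ be Borel and satisfy \eqref{eq:ell}. Suppose that $a=g^2$ obeys
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=*]
\item\label{H1} $\displaystyle\lim_{\ell\downarrow0}\osc(a;\ell)<\epsilon_0$;
\item\label{H2} for every $\sigma>0$ there is $C_\sigma<\infty$ such that
\[
 \bigl|\{z\in I:|a(z+h)-a(z)|>\sigma\}\bigr|\le C_\sigma|h|^\beta
\]
for all $h\in\R$ and all intervals $I$ of length one.
\end{enumerate}
Then, for every deterministic $u_0\in L^2(\T)$ and every $T>0$,
equation \eqref{eq:she} has a weak solution, and all weak solutions
have the same law on $C([0,T];L^2(\T))$.
\end{theorem}

The dependence of $C_\sigma$ on $\sigma$ is unrestricted. Here are some
coefficients to which the theorem applies.

\begin{corollary}[Three classes of coefficients]\label{cor:examples}
Assume \eqref{eq:ell}. The conclusion of Theorem~\ref{thm:main} holds
in each of the following cases.
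\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $g$ is uniformly continuous.
\item $\iint_{\R^2}|g(z)-g(z')|^p|z-z'|^{-2}\,dz\,dz'<\infty$ for some
$1<p<\infty$.
\item $g=g_1+g_2$, where $g_1$ is as in \textup{(i)} or \textup{(ii)}
and, for some $0<\beta\le1$,
\[
 \sup_{|I|=1}\int_I|g_2(z+h)-g_2(z)|\,dz=O(|h|^\beta),\qquad
 \|g_2\|_\infty\le\frac{\epsilon_0(\beta,c_0,C_0)}{8C_0}.
\]
\end{enumerate}
\end{corollary}

Case (i) contains \cite[Theorem~1.1]{Han}. Case (ii) involves no
smallness assumption. It includes $g=2+\sin f$, where
$f\in H^{1/2}(\R)$ is essentially unbounded on every interval. This
coefficient has essential range $[1,3]$ on every interval, so no
modification on a null set has even a one-sided limit at any point.
In case (iii), $g_2$ can be a small multiple of $\sin(1/z)$, or of the
indicator of a bounded set whose boundary has upper box dimension less
than one.

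\subsection{Weak uniqueness and regularity of the coefficient}
For a driftless equation in finite dimensions with bounded, uniformly
elliptic covariance, the law is unique if the covariance is
continuous~\cite{SV}, or more generally has vanishing mean
oscillation~\cite{Krylov}. Measurability suffices in dimension
one~\cite{ES} and does not suffice in dimension three~\cite{Nad}.

For the heat equation with white noise, pathwise uniqueness is known
for H\"older exponents above $3/4$~\cite{MP} and at $3/4$~\cite{LXY}.
Below that exponent, uniqueness in law can fail for a coefficient that
vanishes~\cite{MMP}. Under \eqref{eq:ell}, Han obtained uniqueness in
law first above $2/3$~\cite{Han0} and then for every positive
exponent~\cite{Han}. The latter proof uses a Gaussian expansion whose
depth grows without bound as the exponent decreases.

Two recent preprints treat degenerate coefficients with additional
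structure. Concave coefficients are studied in~\cite{Concave}.
Uniqueness in law among nonnegative solutions is proved
in~\cite{Nonneg} for continuous nondecreasing coefficients of at most
linear growth that vanish at zero. We know of no earlier uniqueness
theorem for \eqref{eq:she} that allows $g^2$ to be essentially
discontinuous everywhere.

\subsection{Beyond small oscillation}
The one-dimensional theory suggests that \eqref{eq:ell} alone should
imply uniqueness in law. Theorem~\ref{thm:main} falls short of that
statement, which we can neither prove nor disprove. Our estimate loses
a power of the smoothing scale. Hypothesis \ref{H1} makes the power
small, and \ref{H2} compensates for the loss. In particular the theorem
does not cover large jumps, and we have not removed \ref{H2} for
coefficients of vanishing mean oscillation.

\subsection{Main ideas of the proof}
Let $b$ be a mollification of $a$ at scale $\eta$, and let $P_t$ be the
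semigroup of the equation with diffusion $\sqrt b$. For a weak solution
$U$, the error $\E\Psi(U_t)-P_t\Psi(u_0)$ is controlled by the product
of two quantities. One is the size of the second differences of
$P_t\Psi$. The other is the space-time integral of $|a-b|(U)$.

\subsubsection{Reduction to one functional}
The semigroup preserves the cone of functionals with nonnegative second
differences in nonnegative directions. This is the comparison principle
of Cox, Fleischmann and Greven~\cite{CFG}; versions for the heat
equation appear in~\cite{JKM,CK}. It reduces the first quantity to the
case $Q(u)=\frac12(\int u)^2$. Here $P_tQ=Q+\frac12A_t$, where $A_t$ is
the expected total quadratic variation.

\subsubsection{From separated perturbations to the diagonal}
We localize the coupling of Mueller~\cite{Mueller}, using singular test
functions of the kind used by Iscoe~\cite{Iscoe} for super-Brownian
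motion. Two perturbations at distance $d$ then interact only if one of
them survives to scale $d$. Under \ref{H1}, this bounds the mixed
difference of $P_tQ$ by twice that of $Q$ for a time much longer than
$d^2$. An explicit formula for quadratic functionals turns this into a
bound $2d^{-\kappa}$ up to a fixed time, and then into a bound
$C\eta^{-2\kappa}$ on the diagonal, with $\kappa$ small. This step,
Theorem~\ref{thm:hess}, is the core of the paper.

\subsubsection{Closing the estimate}
An occupation estimate of Krylov type and \ref{H2} show that the set
where $|a-b|>\sigma$ contributes a positive power of $\eta$. The proof
of that estimate combines a square function bound with a drift adapted
from Eldan, Mikulincer and Zhai~\cite{EMZ}. Off this set, $a$ lies
between $b/\theta$ and $\theta b$ with $\theta$ close to one.
Multiplying the variance by $\theta$ amounts to dilating space and
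time, and its effect is small uniformly in $\eta$.

\section{Solution framework and the directionally convex order}

\subsection{Elliptic processes and smooth equations}
Put $\lambda=c_0^2/2$ and $\Lambda=2C_0^2$. Unless indicated otherwise,
$c$ and $C$ depend only on $\lambda$ and $\Lambda$. We write
$S_t=e^{t\Delta}$, $p_t$ for its kernel, and $|x|$ for the distance
from $x\in\T$ to zero. We fix a smooth probability density $\rho$
supported in $[-\frac12,\frac12]$ and set
$\rho_\eta=\eta^{-1}\rho(\cdot/\eta)$. Filtrations satisfy the usual
conditions. A martingale measure with \emph{intensity} $q$ is a
continuous orthogonal martingale measure $M$, in the sense
of~\cite{Walsh}, with
$\langle M(\varphi)\rangle_t=\int_0^t\int\varphi^2q\,dx\,ds$.

\begin{definition}
An \emph{elliptic process} is a process
\[
 X_t=S_tX_0+\zeta_t,\qquad \zeta_t=\int_0^tS_{t-s}\,dM_s,
\]
where $X_0\in L^2(\T)$ is $\mathcal F_0$-measurable and $M$ has a
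predictable intensity with values in $[\lambda,\Lambda]$.
\end{definition}

This class is stable under restarting at a bounded stopping time and
under conditioning on an event in $\mathcal F_0$. A weak solution $U$
is elliptic with $q=a(U)$. When necessary we continue it beyond its
horizon with constant intensity. The field $\zeta$ has a continuous
version, and
\begin{equation}\label{eq:mom}
 \|\zeta_t(x)-\zeta_s(y)\|_{L^p(\Omega)}
 \le C_p\bigl(|t-s|^{1/4}+|x-y|^{1/2}\bigr),\qquad s,t\le4.
\end{equation}
The same holds on circles of length between one and two.

A \emph{smooth variance} is a function $b\in C^2(\R;[\lambda,\Lambda])$
with $b'$ and $b''$ bounded. The \emph{$b$-equation}
$dV=\Delta V\,dt+\sqrt{b(V)}\,dW$ has a pathwise unique strong
solution. Its semigroup is $P_t^b$, or simply $P_t$. We set
\[
 A_t(u)=\E_u\int_0^t\int_\T b(V_s(x))\,dx\,ds.
\]

\subsection{The order and its propagation}
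A \emph{functional} is a continuous map $\Psi:C(\T)\to\R$ of at most
quadratic growth. Let $\nabla_\phi\Psi(u)=\Psi(u+\phi)-\Psi(u)$. We
write $\Psi\preceq\Psi'$ if
\[
 \nabla_\phi\nabla_\psi\Psi\le\nabla_\phi\nabla_\psi\Psi'
 \qquad\text{for all continuous }\phi,\psi\ge0.
\]
Functionals with $0\preceq\Psi$ are called directionally convex. Since
\begin{equation}\label{eq:cut}
 \nabla_{\phi+\phi'}\Psi(u)=\nabla_\phi\Psi(u)+\nabla_{\phi'}\Psi(u+\phi),
\end{equation}
a bound that is uniform in $u$ and linear in $\|\phi\|_1$ may be proved
after cutting $\phi$ into finitely many nonnegative pieces of small
height and small support.

For an even kernel $k\in L^1(\T)$ put
\[
 Q_k(u)=\frac12\iint k(x-y)u(x)u(y)\,dx\,dy,\qquad Q=Q_1.
\]
Thus $\nabla_\phi\nabla_\psi Q=\|\phi\|_1\|\psi\|_1$ for
$\phi,\psi\ge0$. The It\^o isometry gives
\begin{equation}\label{eq:quad}
 P_tQ_k(u)=Q_k(S_tu)+\frac12\int_0^t(S_{2(t-s)}k)(0)\,dA_s(u).
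\end{equation}
This also holds for the Dirac mass $k=\delta_0$, where
$Q_{\delta_0}(u)=\frac12\|u\|_2^2$.

Parts (i) and (ii) of the next lemma are known; see \cite{FP} and
\cite{CFG,JKM}. We recall the arguments, the first of which also
gives (iii).

\begin{lemma}[Contraction, convexity and locality]\label{lem:lattice}
Let $b$ be a smooth variance, and let $V,V'$ solve the $b$-equation
from continuous data $u,u'$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $V,V'$ have the same noise, then
$\E\|V_t-V'_t\|_1\le\|u-u'\|_1$.
\item If $\Psi\preceq\Psi'$, then $P_t\Psi\preceq P_t\Psi'$.
\item Suppose instead that $V'$ lives on $\R/\theta\mathbb Z$, with
$\theta\in[1,2]$ rational, and that the two noises agree on
$(-\frac12,\frac12)$. For $t\le1$ and $|x|\le\frac18$,
\[
 \E|V_t(x)-V'_t(x)|\le\sup_{|y|\le1/2}|u(y)-u'(y)|
 +C(1+\|u\|_\infty+\|u'\|_\infty)e^{-c/t}.
\]
\end{enumerate}
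\end{lemma}

\begin{proof}
Use the finite difference system
\[
 dV_i=n^2(V_{i+1}-2V_i+V_{i-1})\,dt+\sqrt{n\,b(V_i)}\,dB_i,
\]
where $B_i$ is the normalized noise of the $i$th cell of length $1/n$.
For Lipschitz coefficients, its linear interpolation converges to $V$
uniformly on bounded time intervals, in every $L^p(\Omega)$.
See~\cite{Gyongy}; the proof given there for Dirichlet conditions also
applies to periodic ones.

At a site where the noises agree, the diffusion coefficient of
$V_i-V_i'$ is at most a constant times $|V_i-V_i'|$. There is no local
time at zero, so $\E|V_i-V'_i|$ is a subsolution of the discrete heat
equation at that site. Summing over sites proves (i). For (iii), take
$\theta n$ integer and use the maximum principle on
$[-\frac14,\frac14]$. The boundary values are at most
$C(1+\|u\|_\infty+\|u'\|_\infty)$. As $n\to\infty$, the probability
that the random walk from $x$ leaves this interval by time $t$ has a
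limit at most $Ce^{-c/t}$.

A continuous function on $\R^n$ is directionally convex if and only if
it is convex in each coordinate and its increments in each coordinate
are nondecreasing in the others. The linear part of the system
preserves this property because its flow has nonnegative entries. The
noise at one site is a one-dimensional martingale diffusion with
Lipschitz coefficient. Its semigroup preserves nonnegative functions,
nondecreasing functions and convex functions~\cite{Hobson}, and hence
also preserves the property. Trotter's formula and the limit
$n\to\infty$ prove (ii).
\end{proof}

\begin{lemma}[Comparison with an elliptic process]\label{lem:comp}
Let $b$ be a smooth variance and suppose that
$0\preceq P_s\Psi\preceq KQ$ for $0\le s\le t$. Let $X$ be elliptic
with intensity $q$, with $X_0$ continuous and
$\E\|X_0\|_\infty^2<\infty$. Then
\[
 -\frac K2\E\int_0^t\!\!\int(b(X)-q)^+
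 \le\E\Psi(X_t)-\E P_t\Psi(X_0)
 \le\frac K2\E\int_0^t\!\!\int(q-b(X))^+.
\]
\end{lemma}

\begin{proof}
First consider one step of length $h\le1$ and a functional
$0\preceq v\preceq KQ$, conditionally on $\mathcal F_0$. Let $G$ be the
Gaussian elliptic process from $X_0$ with intensity
$\bar q(s,x)=b(S_sX_0(x))$.

Let $e_1,\dots,e_n$ be the partition of unity by hat functions of mesh
$1/n$, and let $f$ be a mollification of
$\xi\mapsto v(n\sum_i\xi_ie_i)$ on $\R^n$. Since $\|ne_i\|_1=1$, we
have $0\le\partial_i\partial_jf\le K$. Put $e_i^s=S_{h-s}e_i$. Let
$f_s$ be the convolution of $f$ with the centered Gaussian law of
covariance $\int_s^h\int\bar q\,e_i^re_j^r\,dx\,dr$. It\^o's formula
for $f_s$ along the martingale $\xi_s=(\langle X_s,e_i^s\rangle)_i$
gives
\[
 \E f(\xi_h)-f_0(\xi_0)=\frac12\E\int_0^h\!\!\int(q-\bar q)
 \sum_{i,j}\partial_i\partial_jf_s(\xi_s)\,e_i^se_j^s\,dx\,ds.
\]
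The sum lies in $[0,K]$, because $e_i^s\ge0$ and $\sum_ie_i^s=1$.
Remove the mollification and let $n\to\infty$. By dominated
convergence, $\E v(X_h)-\E v(G_h)$ lies between
$-\frac K2\E\iint(\bar q-q)^+$ and $\frac K2\E\iint(q-\bar q)^+$.

The same bounds hold for the solution of the $b$-equation in place of
$X$. For either process, \eqref{eq:mom} gives
$\E|b(X_s(x))-\bar q(s,x)|\le C\|b'\|_\infty s^{1/4}$. Subtraction
therefore proves the asserted inequalities for
$\E v(X_h)-P_hv(X_0)$, up to an error $CK\|b'\|_\infty h^{5/4}$.
Apply this on $[jh,(j+1)h]$ with $v=P_{t-(j+1)h}\Psi$, sum over $j$,
and let $h\to0$.
\end{proof}

\section{Occupation of small sets of states}

\subsection{Main result}
The following estimate needs no regularity of the intensity.

\begin{proposition}[Occupation estimate]\label{prop:krylov}
There is $\gamma=\gamma(\lambda,\Lambda)\in(0,1)$ with the following
property. Let $X$ be elliptic, $0<t\le1$, and $J\subset\T$ an arc with
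$|J|\ge\sqrt t$. If $f:\R\to[0,1]$ is Borel and has mean at most
$\delta$ on every interval of length $t^{1/4}$, then
\[
 \E\int_0^t\int_Jf(X_s(x))\,dx\,ds\le C\delta^\gamma\,t|J|.
\]
\end{proposition}

\subsection{Proof and supporting estimates}
The value $X_T(x)$ is the endpoint of a real martingale. The first
lemma compares such an endpoint with a Gaussian variable when the
normalized variance changes little from one time scale to the next.
The second shows that this happens at most points $(T,x)$. Set
\[
 m=\lambda/3,\qquad m'=4\Lambda,\qquad \mu=1-\frac m{2m'}.
\]

\begin{lemma}[Slowly varying variance]\label{lem:mart}
Let $s_0<s_1<\cdots\uparrow T$ and $\upsilon>0$. Suppose that
$Y-Y_{s_0}$ is a continuous martingale on $[s_0,T]$ with
\[
 \langle Y\rangle_{s_{k+1}}-\langle Y\rangle_{s_k}
 =\upsilon(1-\mu)\mu^kv_k,\qquad m\le v_k\le m'.
\]
Put $\mathcal S=\sum_{k\ge0}(v_{k+1}-v_k)^2$, and let $\Gamma$ have law
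$N(0,m\upsilon)$. For Borel $f:\R\to[0,1]$ and $K\ge1$,
\[
 \E[f(Y_T);\,\mathcal S\le K]
 \le e^{CK}\sup_z\bigl(\E f(z+\Gamma)\bigr)^{1/2}+e^{-K}.
\]
\end{lemma}

\begin{proof}
We may take $\upsilon=1$. Put $v_{-1}=m$. For $s_k\le s<s_{k+1}$ define
\[
 \Sigma_s=\mu^kv_{k-1}-\langle Y\rangle_s+\langle Y\rangle_{s_k},\qquad
 \frac1{R_s}=\frac1m+\int_{s_0}^s\frac{d\langle Y\rangle}{\Sigma^2},
 \qquad H_s=\frac{R_s}{\Sigma_s}.
\]
The choice of $\mu$ gives $\frac12m\mu^k\le\Sigma_s\le m'\mu^k$.
Consequently $R_s$ is comparable to $\mu^k$, and
\[
 c\le H\le C,\qquad dR=-H^2\,d\langle Y\rangle,\qquad
 R_{s_0}=m,\qquad R_T=0.
\]
The jump of $\Sigma$ at $s_{k+1}$ is $\mu^k(v_k-v_{k-1})$. The
difference $1/R-1/\Sigma$ starts at zero and is constant between these
jumps. Hence $|H_s-1|\le C\sum_{j<k}\mu^{k-j}|v_j-v_{j-1}|$ on the
$k$th interval. Young's inequality gives
\[
 \mathcal A:=\int_{s_0}^T\frac{(H-1)^2}{R}\,d\langle Y\rangle
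 \le C(1+\mathcal S).
\]

For $s<T$ put $Z_s=\int_{s_0}^s(H-1)R^{-1}dY$ and
$\mathcal C_s=\int_{s_0}^sH^2Z^2\,d\langle Y\rangle$. It\^o's formula
for $RZ$ and $RZ^2$ yields
\begin{align}
 Y_s-Y_{s_0}+R_sZ_s&=\int_{s_0}^sH\,(dY-HZ\,d\langle Y\rangle),
 \label{eq:drift}\\
 \mathcal C_s&\le\mathcal A+L_s,\qquad L_s=2\int_{s_0}^s(H-1)Z\,dY.\notag
\end{align}
We have $\langle L\rangle\le C_1\mathcal C$. Outside an event of
probability $e^{-K}$, the exponential martingale inequality gives
$L_s\le\frac12\mathcal C_s+C_1K$ for all $s<T$. Outside that event,
$\mathcal S\le K$ therefore implies $\mathcal C_T<C_2K$.

Let $\tau=T\wedge\inf\{s:\mathcal C_s\ge C_2K\}$ and
\[
 d\widetilde\Pb=\exp\Bigl(\int_{s_0}^\tau HZ\,dY
 -\tfrac12\mathcal C_\tau\Bigr)d\Pb,\qquad
 \widetilde\Gamma=\int_{s_0}^TH\,
 \bigl(dY-\mathbf1_{\{s<\tau\}}HZ\,d\langle Y\rangle\bigr).
\]
Under $\widetilde\Pb$, the variable $\widetilde\Gamma$ is the endpoint
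of a continuous martingale with total bracket $R_{s_0}-R_T=m$. It is
thus $N(0,m)$ and independent of $\mathcal F_{s_0}$.

On $\{\mathcal C_T<C_2K\}$ the integral $\int Z^2(-dR)$ is finite,
which forces $\liminf_{s\uparrow T}R_s|Z_s|=0$. By \eqref{eq:drift},
$Y_T=Y_{s_0}+\widetilde\Gamma$ on this event. Finally,
$\widetilde\E(d\Pb/d\widetilde\Pb)^2\le e^{C_2K}$, and the
Cauchy--Schwarz inequality completes the proof.
\end{proof}

For $j\ge0$ define kernels on $\R\times\T$ by
\[
 \mathsf k_j(s,y)=\frac{p_s(y)^2}{(1-\mu)\mu^j}\,
 \mathbf1_{\{\mu^{2j+2}<s\le\mu^{2j}\}}.
\]
The bounds $(8\pi s)^{-1/2}\le p_{2s}(0)\le(8\pi s)^{-1/2}+1$ show that
$\int\mathsf k_j\in[\frac13,4]$. Writing $|w|=|s|^{1/2}+|y|$ for
$w=(s,y)$, the usual heat kernel estimates also give
\begin{equation}\label{eq:kern}
 \int\mathsf k_j=\frac1{\sqrt{2\pi}}+O(\mu^j),\quad
 \int|w|\,\mathsf k_j(w)\,dw\le C\mu^j,\quad
 \|\mathsf k_j(\cdot+w)-\mathsf k_j\|_1\le C\mu^{-j}|w|.
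\end{equation}
A \emph{box of size $r$} is the product of a time interval of length
$r^2$ and an arc of length $r$.

\begin{lemma}[Square function]\label{lem:square}
Let $0\le q\le\Lambda$ on $\R\times\T$ and put
$\mathcal S_r=\sum_{j:\,\mu^j\le r}((\mathsf k_{j+1}-\mathsf k_j)*q)^2$.
For every box $B$ of size $r\le1$ and every $K>0$,
\[
 |B\cap\{\mathcal S_r>K\}|\le Ce^{-cK}|B|.
\]
\end{lemma}

\begin{proof}
At frequency $(\omega,n)$ put $\nu=|\omega|^{1/2}+|n|$. By
\eqref{eq:kern},
\[
 |\widehat{\mathsf k}_{j+1}-\widehat{\mathsf k}_j|
 \le C\mu^j+C\min\{\nu\mu^j,(\nu\mu^j)^{-1}\}.
\]
The sum of the squares is bounded uniformly in the frequency.

Let $B'$ be a box of size $r'\le r$. Split $q$ into its restriction to
the parabolic $r'$-neighborhood of $B'$ and a remainder. By
Plancherel, the first part contributes at most $C$ to the mean of
$\mathcal S_{r'}$ on $B'$. By the second bound in \eqref{eq:kern}, the
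remainder contributes at most $C\sum_{\mu^j\le r'}(\mu^j/r')^2\le C$.
By the third bound, $\mathcal S_r-\mathcal S_{r'}$ varies on $B'$ by at
most $C\sum_{\mu^j>r'}r'\mu^{-j}\le C$.

Thus $\mathcal S_r$ has bounded mean on $B$ and bounded mean
oscillation on its parabolic dyadic subboxes. The John--Nirenberg
inequality~\cite{JN} gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:krylov}]
We may assume $|J|=\sqrt t$. Extend $q$ by zero to negative times. Fix
$(T,x)\in(0,t]\times J$, and let $j$ be the first index with
$\mu^{2j}\le T$. Lemma~\ref{lem:mart} applies with
\[
 Y_s=S_{T-s}X_s(x),\quad s_k=T-\mu^{2j+2k},\quad
 \upsilon=\mu^j,\quad v_k=(\mathsf k_{j+k}*q)(T,x).
\]
Here $\mathcal S\le\mathcal S_{\sqrt t}(T,x)$. Since $\upsilon$ is
comparable to $\sqrt T$, we have
$\E f(z+\Gamma)\le C\delta(t/T)^{1/4}$. Integrate over $(T,x)$, and
apply Lemma~\ref{lem:square} to each realization of $q$. This gives
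\[
 \frac1{t|J|}\,\E\int_0^t\int_Jf(X_T(x))\,dx\,dT
 \le Ce^{CK}\delta^{1/2}+Ce^{-cK}.
\]
For small $\delta$, take $K$ to be a small multiple of
$\log(1/\delta)$. For other $\delta$ the assertion is trivial.
\end{proof}

\section{Local coupling and separated perturbations}

\subsection{Main results}
Throughout this section $b$ is a smooth variance. Lipschitz constants
of functionals refer to the $L^1(\T)$ norm. The constants below do not
depend on the derivatives of $b$.

\begin{proposition}[First differences]\label{prop:first}
If $t\le\frac1{16}$ and $\osc(b;2t^{1/4})\le\epsilon\le1$, then $A_t$
is Lipschitz with constant at most $C\epsilon^{\gamma/2}t^{3/4}$.
\end{proposition}

\begin{proposition}[Separated second differences]\label{prop:sep}
Suppose that $A_s$ is $L$-Lipschitz for every $s\le t$. If
$\phi,\psi\ge0$ have supports at distance at least $d>0$, then
\[
 |\nabla_\phi\nabla_\psi A_t|\le CLd^{-3/2}\|\phi\|_1\|\psi\|_1.
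\]
\end{proposition}

\subsection{Proofs and supporting coupling estimates}
We begin with a form of the coupling in~\cite{Mueller}.

\begin{lemma}[Ordered coupling]\label{lem:coupling}
Let $r_0>0$, and let $u$ and $\phi_1,\phi_2\ge0$ be continuous. There
are continuous fields $V$ and $D^1,D^2\ge0$ such that $V$ and $V+D^i$
solve the $b$-equation from $u$ and $u+\phi_i$, each with its own white
noise. Their martingale measures are integrals against three
independent white noises. That of $D^i$ has an intensity $q^i$
satisfying
\begin{equation}\label{eq:branch}
 \lambda\min(D^i/\sqrt{r_0},1)\le q^i\le4\Lambda\mathbf1_{\{D^i>0\}}.
\end{equation}
\end{lemma}

\begin{proof}
Take independent white noises $W,W^1,W^2$. Define
$\vartheta:\R\to[0,\pi/2]$ by
$\sin^2\vartheta(y)=\min(y^+/\sqrt{r_0},1)$. Drive $V$ by $W$, and
drive $V^i=V+D^i$ by the white noise
$\cos\vartheta(D^i)\,dW+\sin\vartheta(D^i)\,dW^i$. Then
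\[
 q^i=\bigl(\sqrt{b(V^i)}\cos\vartheta(D^i)-\sqrt{b(V)}\bigr)^2
 +b(V^i)\sin^2\vartheta(D^i),
\]
which satisfies \eqref{eq:branch} if $D^i\ge0$.

To construct such a solution, approximate $\vartheta$ uniformly by
Lipschitz functions vanishing at zero. Each approximate system has a
strong solution, and the noise coefficients of $D^i$ are bounded by a
constant times $|D^i|$. The proof of Lemma~\ref{lem:lattice}(i) gives
$\E\|D^i_t\|_1\le\|\phi_i\|_1=\E\int D^i_t$, so $D^i\ge0$. The laws are
tight by \eqref{eq:mom}. Since the coefficients are bounded and
converge uniformly, every limit is a weak solution of the system, and
it satisfies $D^i\ge0$.
\end{proof}

Call $\phi\ge0$ an \emph{$r$-bump at $x_0$} if $\phi\le\sqrt r/2$ and
$\phi$ is supported in $\{|x-x_0|\le r/2\}$. Put
$B_r=[0,r^2)\times\{|x-x_0|<r\}$. For a field $D$, define the stopping
time
\[
 \tau_r=\inf\{s:\ D_s(x)>0\text{ for some }x\text{ with }(s,x)\notin B_r\}.
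\]

\begin{lemma}[Local extinction]\label{lem:extinct}
Let $r\le\frac14$ and let $\phi$ be an $r$-bump at $x_0$. Suppose that
$D_t=S_t\phi+\int_0^tS_{t-s}\,dN_s$ is nonnegative, and that $N$ has
intensity $q$ with $\lambda\min(D/\sqrt r,1)\le q\le4\Lambda$. Then
\[
 \Pb(\tau_r<\infty)\le Cr^{-3/2}\|\phi\|_1.
\]
\end{lemma}

\begin{proof}
Passing to $r^{-1/2}D_{r^2t}(x_0+rx)$, we may take $r=1$ and $x_0=0$ on
a circle of length at least four. The mass $\|D_t\|_1$ is a nonnegative
martingale, so zero is absorbing.

\emph{Large values are unlikely.}
Let $\tau$ be the first time the mass equals one. Optional stopping
gives
\[
 \Pb(\tau\le1)\le\|\phi\|_1,\qquad
 \E\int_0^{\tau\wedge1}\!\!\int q\le\E\|D_{\tau\wedge1}\|_1^2\le\|\phi\|_1.
\]
Let $\zeta$ be the stochastic convolution of $N$ stopped at $\tau$. Use
the factorization formula \cite[Chapter~5]{DPZ} with exponent $1/5$.
On $0<s\le1$, the kernel $s^{-2/5}p_s^2$ is integrable and the kernel
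$s^{-4/5}p_s$ belongs to $L^{8/7}$, uniformly in the length of the
circle. The inequalities of H\"older, Burkholder and Young thus give
\[
 \E\sup_{t\le1}\|\zeta_t\|_\infty^8
 \le C\,\E\int_0^{\tau\wedge1}\!\!\int q^4\le C\|\phi\|_1.
\]
Since $S_t\phi\le\frac12$, the time
$\tau'=\inf\{t:\|D_t\|_\infty\ge1\}$ satisfies
$\Pb(\tau'\le1)\le C\|\phi\|_1$.

\emph{Small values die out.}
Let $\chi$ be smooth, equal to one on $\{|x|\le\frac12\}$ and zero on
$\{|x|\ge1\}$. For $t\le1$ and $\delta>0$ put
\[
 w=(1-t)\chi^2,\qquad \varphi=\frac{K}{w+\delta}.
\]
As $(\partial_xw)^2\le Cw$, we have
$\partial_t\varphi+\Delta\varphi\le CK^{-1}\varphi^2$. Fix $K$,
independently of $\delta$, so that this is at most
$\frac\lambda4\varphi^2$. Before $\tau'$ we have $q\ge\lambda D$.
It\^o's formula then shows that
\[
 \mathcal E_t=\exp\Bigl(-\langle D_t,\varphi_t\rangle
 -\frac\lambda4\int_0^t\langle D_s,\varphi_s^2\rangle\,ds\Bigr)
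\]
is a submartingale up to $1\wedge\tau'$. Hence
$\E[1-\mathcal E_{1\wedge\tau'}]\le\langle\phi,\varphi_0\rangle\le K\|\phi\|_1$.

If $\tau_1<\infty$, then either $D_1\ne0$, or $D$ is positive on an
open subset of $(0,1)\times\{|x|>1\}$. In both cases
$\mathcal E_1\to0$ as $\delta\to0$. Fatou's lemma gives
$\Pb(\tau_1<\infty,\ \tau'>1)\le K\|\phi\|_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Put $\ell=t^{1/4}$, $\bar b=b*\rho_\ell$ and $f=b-\bar b$. The
oscillation bound gives $\|\bar b'\|_\infty\le C\epsilon/\ell$. It also
shows that $|f|$ has mean at most $C\epsilon$ on every interval of
length $\ell$. By Lemma~\ref{lem:lattice}(i), the contribution of
$\bar b$ to $A_t$ has Lipschitz constant at most $C\epsilon t^{3/4}$.

It remains to treat $A^f(u)=\E_u\int_0^t\int f(V)$. Fix a dyadic
$r_0\le\frac14$. Comparing two states with their minimum and using
\eqref{eq:cut}, it suffices to bound $\nabla_\phi A^f$ for an
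$r_0$-bump $\phi$. Lemma~\ref{lem:coupling} gives
\[
 \nabla_\phi A^f(u)=\E\int_0^t\!\!\int\bigl(f(V+D)-f(V)\bigr).
\]
The region $B_{r_0}$ contributes at most
$\|f'\|_\infty r_0^2\|\phi\|_1$. Up to a null set, the rest of
$[0,t]\times\T$ is covered by the shells $B_{2r}\setminus B_r$, with
$r\in[r_0,\frac14]$ dyadic.

On such a shell the integrand vanishes before $\tau_r$. On
$\{\tau_r\le t\}$, restart $V$ and $V+D$ at $\tau_r$. The conditional
mean of the integral of $|f(V+D)|+|f(V)|$ over the remaining part of
the shell is at most $Cr^3$. By Proposition~\ref{prop:krylov}, it is
also at most $C\epsilon^\gamma t\max(r,\sqrt t)$.
Lemma~\ref{lem:extinct} applies for every $r\in[r_0,\frac14]$. The
shells therefore contribute at most
\[
 C\|\phi\|_1\Bigl(\sum_{r\le\sqrt t}
 \min\{r^{3/2},\epsilon^\gamma t^{3/2}r^{-3/2}\}
 +\sum_{r>\sqrt t}\epsilon^\gamma t\,r^{-1/2}\Bigr)
 \le C\epsilon^{\gamma/2}t^{3/4}\|\phi\|_1.
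\]
Thus $A^f$ has Lipschitz constant at most
$\|f'\|_\infty r_0^2+C\epsilon^{\gamma/2}t^{3/4}$. Let $r_0\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Put $r=d/3$. By \eqref{eq:cut}, we may assume that $\phi$ and $\psi$
are nonzero $r$-bumps whose centers are at distance at least $d$. Apply
Lemma~\ref{lem:coupling} with $r_0=r$, $\phi_1=\phi$ and $\phi_2=\psi$.
Let $\tau^i$ be the time $\tau_r$ for $D^i$ and its own center, and put
$\tau=\tau^1\wedge\tau^2\wedge t$.

Before $\tau$ we have $D^1D^2=0$, and by \eqref{eq:branch} the noise of
$D^i$ vanishes where $D^i$ does. It follows that $V+D^1+D^2$ has
intensity $b(V+D^1+D^2)$ before $\tau$. So all four fields
\[
 V,\qquad V+D^1,\qquad V+D^2,\qquad V+D^1+D^2
\]
solve the $b$-equation up to $\tau$. By pathwise uniqueness and the
strong Markov property, each of them, denoted by $X$, satisfies
\[
 A_t(X_0)=\E\Bigl[\int_0^\tau\!\!\int b(X)+A_{t-\tau}(X_\tau)\Bigr].
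\]
Take the alternating sum. The integrals cancel pointwise, again because
$D^1D^2=0$. Since $A_0=0$, we obtain
\begin{align*}
 |\nabla_\phi\nabla_\psi A_t(u)|
 &\le2L\,\E\bigl[\min(\|D^1_\tau\|_1,\|D^2_\tau\|_1);\ \tau<t\bigr]\\
 &\le2L\,\E\bigl[\|D^2_\tau\|_1;\ \tau^1<\infty\bigr]
    +2L\,\E\bigl[\|D^1_\tau\|_1;\ \tau^2<\infty\bigr].
\end{align*}

The nonnegative martingale $\|D^2_{s\wedge\tau}\|_1$ has zero
covariation with the martingale measure of $D^1$, as $q^1q^2=0$ before
$\tau$. Under the probability measure with density
$\|D^2_\tau\|_1/\|\psi\|_1$, that martingale measure therefore acquires
no drift and keeps its intensity. Lemma~\ref{lem:extinct} under this
measure gives
\[
 \E\bigl[\|D^2_\tau\|_1;\ \tau^1<\infty\bigr]
 \le Cr^{-3/2}\|\phi\|_1\|\psi\|_1.
\]
The other term is symmetric.
\end{proof}

\section{Second differences of the semigroup}

\begin{theorem}[An arbitrarily small power loss]\label{thm:hess}
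For $0<\kappa\le\frac12$ there is $\epsilon_\kappa\in(0,1]$, depending
only on $\kappa,\lambda,\Lambda$, with the following property. Let
$T_0\le\frac1{16}$, and let $b$ be a smooth variance with
$\osc(b;2T_0^{1/4})\le\epsilon_\kappa$. Then there is an even kernel
$k_*$ such that
\[
 0\preceq P_tQ\preceq Q_{k_*}\quad(t\le T_0),\qquad
 1\le k_*(x)\le\min\bigl\{2|x|^{-\kappa},\,C(1+\|b''\|_\infty)^\kappa\bigr\}.
\]
\end{theorem}

\begin{proof}
Fix $u$ and nonzero $\phi,\psi\ge0$. Write
\[
 [\Psi]=\frac{\nabla_\phi\nabla_\psi\Psi(u)}{\|\phi\|_1\|\psi\|_1},
 \qquad z(t)=[P_tQ]=1+\tfrac12[A_t].
\]
The function $z$ is Lipschitz, $z(0)=1$, and $z\ge0$ by
Lemma~\ref{lem:lattice}(ii).

\smallskip\noindent\emph{1. An averaging inequality.}
Let $k\ge0$ be integrable, even and nonincreasing in $|x|$, or let
$k=\delta_0$. Then $S_{2s}k$ is maximal at zero, and \eqref{eq:quad}
gives
\[
 [P_sQ_k]\le(S_{2s}k)(0)+\int_0^s(S_{2(s-s')}k)(0)\,dz(s').
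\]
Integrating in $s$ and then by parts, we obtain
\begin{equation}\label{eq:avg}
 \int_0^t[P_sQ_k]\,ds\le\int_0^t(S_{2(t-s)}k)(0)\,z(s)\,ds.
\end{equation}

\smallskip\noindent\emph{2. Times below the smoothing scale.}
Put $B=1+\|b''\|_\infty$. The functional $u\mapsto\int b(u)$ is
$\preceq BQ_{\delta_0}$. By Lemma~\ref{lem:lattice}(ii) and
\eqref{eq:avg}, for $t\le1$,
\[
 z(t)\le1+\frac B2\int_0^tp_{2(t-s)}(0)z(s)\,ds
 \le1+B\int_0^t(t-s)^{-1/2}z(s)\,ds.
\]
Gronwall's lemma bounds $z$ on $[0,1]$ by a constant depending only on
$B$. Moreover,
\begin{equation}\label{eq:fine}
 z(t)\le2\qquad\text{for }t\le(4B)^{-2}.
\end{equation}

\smallskip\noindent\emph{3. The majorant.}
For $0\le d<\frac12$, let $k_*(d)$ be the supremum of $z(t)$ over
$t\le T_0$, all $u$, and all $\phi,\psi$ with supports at distance at
least $d$. This function is nonincreasing and at least one. It is
bounded by Step~2. Put $k_*(\frac12)=1$ and regard $k_*$ as an even
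kernel.

Cut $\phi$ and $\psi$ into pieces whose supports have diameter at most
$\delta$. By \eqref{eq:cut},
\[
 \nabla_\phi\nabla_\psi P_tQ
 \le\iint k_*\bigl((|x-y|-2\delta)^+\bigr)\phi(x)\psi(y)\,dx\,dy.
\]
Letting $\delta\to0$ gives $P_tQ\preceq Q_{k_*}$ for $t\le T_0$. Set
$m_*=\sup_dd^\kappa k_*(d)<\infty$.

We claim that, for an absolute constant $C_3$ and every $t_*>0$,
\begin{equation}\label{eq:step}
 z\le2\text{ on }[0,t_*\wedge T_0]
 \quad\Longrightarrow\quad
 \sup_{t\le T_0}z(t)\le\max\{2,\,C_3m_*t_*^{-\kappa/2}\}.
\end{equation}
Indeed, let $t_*\le t\le T_0$. For every $s\le t_*$,
Lemma~\ref{lem:lattice}(ii) gives
$z(t)=[P_sP_{t-s}Q]\le[P_sQ_{k_*}]$. Average over $s$ and use
\eqref{eq:avg}:
\[
 z(t)\le\frac2{t_*}\int_0^{t_*}\!\int_\T
 p_{2s}(x)\,m_*|x|^{-\kappa}\,dx\,ds\le C_3m_*t_*^{-\kappa/2}.
\]

\smallskip\noindent\emph{4. Absorption.}
Choose $K$ with $C_3K^{-\kappa}\le\frac12$. If the supports of
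$\phi,\psi$ are at distance at least $d>0$,
Propositions~\ref{prop:first} and~\ref{prop:sep} give
\[
 z(t)\le1+C\epsilon_\kappa^{\gamma/2}t^{3/4}d^{-3/2},\qquad t\le T_0.
\]
Fix $\epsilon_\kappa$ so that $C\epsilon_\kappa^{\gamma/2}K^{3/2}\le1$.
Then \eqref{eq:step} applies with $t_*=(Kd)^2$. It gives
$d^\kappa k_*(d)\le\max\{2,m_*/2\}$, and hence $m_*\le2$. For arbitrary
$\phi,\psi$, use \eqref{eq:fine} and \eqref{eq:step} with
$t_*=(4B)^{-2}$. This gives $k_*(0)\le CB^\kappa$.
\end{proof}

\section{Closing the comparison and proving weak uniqueness}
Given $\beta$, set
\[
 \kappa=\beta\gamma/4,\qquad \epsilon_0=\epsilon_\kappa/2.
\]
Assume the hypotheses of Theorem~\ref{thm:main}. By \ref{H1}, we can
fix $0<T_0\le\frac1{16}$ with $\osc(a;2T_0^{1/4})\le\epsilon_0$. Let
$b_n=a*\rho_{1/n}$. Convolution does not increase mean oscillation.
Hence Theorem~\ref{thm:hess} applies to $\theta b_n$ for every $n$ and
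every $\theta\in[\frac12,2]$. Together with
Lemma~\ref{lem:lattice}(ii), it gives
\begin{equation}\label{eq:hessn}
 0\preceq\Psi\preceq Q\quad\Longrightarrow\quad
 0\preceq P_t^{\theta b_n}\Psi\preceq Cn^{2\kappa}Q,\qquad t\le T_0.
\end{equation}
For such $\Psi$ and $t$, Lemma~\ref{lem:comp} shows that
$P_t^{\theta b_n}\Psi$ is pointwise nondecreasing in $\theta$.

\subsection{Multiplying the variance by a constant}

\begin{proposition}[Uniform continuity in the multiplier]\label{prop:scale}
For $0<t\le T_0$ and $u\in C(\T)$,
\[
 \sup_n\bigl(P_t^{\theta b_n}Q(u)-P_t^{b_n/\theta}Q(u)\bigr)\longrightarrow0
\]
as $\theta\downarrow1$ through rational values.
\end{proposition}

\begin{proof}
Let $1<\theta\le2$. It suffices to bound $P_t^{\theta b}Q-P_t^bQ$ for
$b=b_n$ and for $b=b_n/\theta$. With $h=t/J$ and $J$ a positive
integer, this difference equals
\[
 \sum_{j=0}^{J-1}P_{jh}^{\theta b}(P_h^{\theta b}-P_h^b)v_j,
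 \qquad v_j=P^b_{t-(j+1)h}Q.
\]
Let $k_*$ be the kernel of Theorem~\ref{thm:hess} for $b$. We have
$0\preceq Q_{k_*}-v_j\preceq\|k_*\|_\infty Q$, so monotonicity in the
multiplier applies to $Q_{k_*}-v_j$. Write $\mathsf C^b_w(x,y)$ for the
covariance of $V_h(x)$ and $V_h(y)$ in the $b$-equation started from
$w$. The mean $S_hw$ does not depend on $b$, and $\|k_*\|_1\le C$.
Therefore
\begin{equation}\label{eq:cov}
 (P_h^{\theta b}-P_h^b)v_j(w)\le(P_h^{\theta b}-P_h^b)Q_{k_*}(w)
 \le C\|\mathsf C^{\theta b}_w-\mathsf C^b_w\|_\infty.
\end{equation}

If $|x-y|\ge\frac14$, both covariances lie between zero and
$\Lambda\int_0^hp_{2s}(x-y)\,ds\le Ce^{-c/h}$. Otherwise rotate the
circle so that $x,y\in[-\frac18,\frac18]$. Let $V'$ solve the
$b$-equation on $\R/\theta\mathbb Z$ from $w(\cdot/\theta)$. By the
scaling of white noise, $V'_{\theta^2s}(\theta x)$ solves the
$\theta b$-equation on $\T$ from $w$. With $\zeta'=V'-\E V'$, this
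means that
\[
 \mathsf C^{\theta b}_w(x,y)
 =\E\bigl[\zeta'_{\theta^2h}(\theta x)\,\zeta'_{\theta^2h}(\theta y)\bigr].
\]
By \eqref{eq:mom}, replacing the right side by
$\E[\zeta'_h(x)\zeta'_h(y)]$ changes it by at most
$C(\theta-1)^{1/4}$.

Couple $V'$ with the solution $V$ on $\T$ from $w$ as in
Lemma~\ref{lem:lattice}(iii), and put $\zeta=V-\E V$. If $\omega_w$ is
the modulus of continuity of $w$, that lemma gives
\[
 \E|\zeta'_h(x)-\zeta_h(x)|
 \le2\omega_w(\theta-1)+C(1+\|w\|_\infty)e^{-c/h},
\]
and likewise at $y$. Interpolating with the fourth moments in
\eqref{eq:mom}, we find that \eqref{eq:cov} is at most
\[
 C\bigl[(\theta-1)^{1/4}+\omega_w(\theta-1)^{1/3}
 +(1+\|w\|_\infty)e^{-c/h}\bigr].
\]

Under the law $P_{jh}^{\theta b}(u,dw)$, Kolmogorov's criterion and
\eqref{eq:mom} give $\E\|w\|_\infty\le\|u\|_\infty+C$ and
$\E\omega_w(\delta)\le\omega_u(\delta)+C\delta^{1/4}$. All constants
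are independent of $n$. The upper limit in the statement is therefore
at most $C(1+\|u\|_\infty)Je^{-cJ/t}$. Let $J\to\infty$.
\end{proof}

\subsection{The uniqueness argument}

\begin{proof}[Proof of Theorem~\ref{thm:main} (uniqueness)]
Let $U$ be a weak solution. Fix $s>0$ and $0<t\le T_0$ with $s+t\le T$,
and an event $E\in\mathcal F_s$ of positive probability. Write $\E_E$
for expectation conditional on $E$. The process $U_{s+\cdot}$ is
elliptic under this conditioning, $U_s$ is continuous, and
$\E_E\|U_s\|_\infty^2<\infty$.

\smallskip\noindent\emph{1. Bounds by two smooth equations.}
Fix a rational $\theta\in(1,2]$ and put
\[
 \sigma=(1-\theta^{-1})c_0^2,\qquad f_n=(|a-b_n|-\sigma)^+.
\]
Both $(a-\theta b_n)^+$ and $(b_n/\theta-a)^+$ are at most $f_n$. By
Jensen's inequality,
\[
 f_n(z)\le\int\rho_{1/n}(h)\bigl(|a(z-h)-a(z)|-\sigma\bigr)^+dh.
\]
Thus \ref{H2} bounds the integral of $f_n$ on any unit interval by
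$\Lambda C_\sigma n^{-\beta}$. Proposition~\ref{prop:krylov} gives
$\E_E\int_s^{s+t}\int f_n(U)=O(n^{-\beta\gamma})$.

Let $0\preceq\Psi\preceq Q$. By Lemma~\ref{lem:comp} and
\eqref{eq:hessn},
\[
 \E_EP_t^{b_n/\theta}\Psi(U_s)-O(n^{2\kappa-\beta\gamma})
 \le\E_E\Psi(U_{s+t})
 \le\E_EP_t^{\theta b_n}\Psi(U_s)+O(n^{2\kappa-\beta\gamma}).
\]
For fixed $\theta$ the errors tend to zero, since
$2\kappa<\beta\gamma$.

\smallskip\noindent\emph{2. Identification of the transition.}
The value $P_t^{b_n}\Psi$ also lies between $P_t^{b_n/\theta}\Psi$ and
$P_t^{\theta b_n}\Psi$. Monotonicity for $Q-\Psi$ and \eqref{eq:quad}
bound the gap by
\[
 P_t^{\theta b_n}\Psi-P_t^{b_n/\theta}\Psi
 \le P_t^{\theta b_n}Q-P_t^{b_n/\theta}Q\le\Lambda.
\]
Let $n\to\infty$ and then $\theta\downarrow1$.
Proposition~\ref{prop:scale} and dominated convergence give
\begin{equation}\label{eq:trans}
 \E[\Psi(U_{s+t});E]=\lim_{n\to\infty}\E[P_t^{b_n}\Psi(U_s);E].
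\end{equation}

Now let $F(u)=f(\langle u,\varphi_1\rangle,\dots,\langle u,\varphi_k\rangle)$,
with $f\in C_b^2(\R^k)$ and $\varphi_i\in C(\T)$. Then
$-C_FQ\preceq F\preceq C_FQ$ for some $C_F>0$. Thus $F$ is a linear
combination of functionals between $0$ and $Q$, and \eqref{eq:trans}
holds for $F$. These functionals determine probability laws on
$L^2(\T)$.

\smallskip\noindent\emph{3. The initial time and iteration.}
Let $U'$ be a second weak solution from $u_0$. By
Lemma~\ref{lem:lattice}(i), the functionals $P_t^{b_n}F$ have a common
Lipschitz constant $L_F$. Compare both $U_s$ and $U'_s$ with $S_su_0$.
Equations \eqref{eq:mom} and \eqref{eq:trans} give
\[
 |\E F(U_{s+t})-\E F(U'_{s+t})|\le CL_Fs^{1/4}.
\]
Letting $s\downarrow0$ shows that $U_t$ and $U'_t$ have the same law
for $t<T_0\wedge T$.

Finally take $0<t_1<t_2<\cdots$ in $[0,T]$, with $t_1<T_0\wedge T$ and
consecutive gaps at most $T_0$. Apply \eqref{eq:trans} with $s=t_j$,
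$t=t_{j+1}-t_j$ and $E\in\sigma(U_{t_1},\dots,U_{t_j})$. Its right side
depends only on the law of $(U_{t_1},\dots,U_{t_j})$. By induction, $U$
and $U'$ have the same finite-dimensional distributions, and hence the
same path law.
\end{proof}

\subsection{Existence and the examples}

\begin{proof}[Proof of Theorem~\ref{thm:main} (existence)]
Write $\|f\|_*=\sup_{|I|=1}\int_I|f|$. Hypothesis \ref{H2} implies
$\|b_n-a\|_*\to0$. Let $V^n$ solve the $b_n$-equation from $u_0$. By
\eqref{eq:mom}, the fields $V^n_t-S_tu_0$ are tight in
$C([0,T]\times\T)$. Along a subsequence, and on a suitable space, they
converge uniformly almost surely to a field $U_t-S_tu_0$.

Proposition~\ref{prop:krylov}, applied on successive unit intervals,
gives
\begin{equation}\label{eq:klim}
 \E\int_0^T\!\!\int f(V^n)\le C_T\|f\|_*^\gamma
 \qquad\text{for Borel }f:\R\to[0,\Lambda].
\end{equation}
The same bound holds for $U$. For lower semicontinuous $f$ it follows
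from Fatou's lemma. A general $f$ has lower semicontinuous majorants,
bounded by $\Lambda$, whose difference from $f$ is arbitrarily small
in $L^1(\R)$.

For fixed $j$,
\[
 |b_n(V^n)-a(U)|\le|b_n-b_j|(V^n)+|b_j(V^n)-b_j(U)|+|b_j-a|(U).
\]
Let $n\to\infty$ and then $j\to\infty$. By \eqref{eq:klim},
$b_n(V^n)\to a(U)$ in $L^1(\Omega\times[0,T]\times\T)$. We may
therefore pass to the limit in the martingale problem. For smooth
$\varphi$,
\[
 M_t(\varphi)=\langle U_t-u_0,\varphi\rangle
 -\int_0^t\langle U_s,\Delta\varphi\rangle\,ds
\]
is a continuous martingale with bracket $\int_0^t\int\varphi^2a(U)$.
Thus $M$ extends to a martingale measure with intensity $g(U)^2$. Then
$dW=g(U)^{-1}dM$ is a white noise, and $U$ is a mild solution of
\eqref{eq:she} driven by $W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Since $|a(z)-a(z')|\le2C_0|g(z)-g(z')|$, it suffices to estimate the
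increments of $g$.

In case (i), the mean of $|g(z)-g(z')|$ on $I\times I$ tends to zero
uniformly as $|I|\to0$, and the set in \ref{H2} is empty for small $h$.

In case (ii), the mean of $|g(z)-g(z')|^p$ on $I\times I$ is at most
$\iint_{I\times I}|g(z)-g(z')|^p|z-z'|^{-2}$. This tends to zero
uniformly, by absolute continuity of the integral. The function
$\omega(h)=\|g(\cdot+h)-g\|_{L^p}$ is even and subadditive. Hence, for
$h>0$,
\[
 \omega(h)^p\le C_p\,h\int_{h/3}^{2h/3}\omega(s)^ps^{-2}\,ds=O(h).
\]
Chebyshev's inequality gives \ref{H2} with $\beta=1$, and so with every
smaller $\beta$.

In case (iii), apply these bounds to $g_1$ and Chebyshev's inequality
to $g_2$. This gives \ref{H2}. The limit in \ref{H1} is at most
$4C_0\|g_2\|_\infty\le\epsilon_0/2$.
\end{proof}

\end{document}
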